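\documentclass[11pt,a4paper]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\Ex}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\newcommand{\HD}{\operatorname{HD}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\tp}{\mathsf T}

\title{A Stronger Lower Bound on the Hadwiger--Debrunner Numbers\\
and the Exact Exponent in the Planar $(p,3)$-Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Hadwiger--Debrunner number $\HD_d(p,q)$ is the least number of points that suffices to pierce any finite family of convex sets in $\R^d$ in which every $p$ members include $q$ with a common point. Keller recently proved that $\HD_d(p,q)\ge p^{\frac{q-1}{q-d}-o(1)}$ and asked whether this is tight. We prove two results. First, $\HD_d(p,q)=\Omega_d((p/q)^{m_d})$, where $m_d=\sqrt{2d}-O(1)$. For $d\ge4$, this exceeds Keller's bound by a power of $p$ once $q>d+\sqrt{d/2}+O(1)$. The same construction shows that weak $\eps$-nets for convex sets may need $\Omega_d(\eps^{-m_d})$ points, which asymptotically doubles the exponent of Bhore, Browne and Zheng. Second, Keller's exponent is optimal in the basic case $d=2$, $q=3$: we show that $\HD_2(p,3)=O(p^2\log^{14}p)$, where the previous upper bound was $p^{3+o(1)}$. This proof does not use weak $\eps$-nets.
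\end{abstract}

\section{Introduction}

\subsection{Background}

\textbf{The Hadwiger--Debrunner numbers.}
A family of at least $p$ nonempty sets has the \emph{$(p,q)$ property} if every $p$ of its members include $q$ with a common point. Its \emph{piercing number} $\tau$ is the smallest size of a set that meets all its members. Answering a question of Hadwiger and Debrunner~\cite{HD57}, Alon and Kleitman~\cite{AK92} showed that for $p\ge q\ge d+1$, finite families of convex sets in $\R^d$ with the $(p,q)$ property have bounded piercing number. The best bound is denoted by $\HD_d(p,q)$. Its exponent as $p\to\infty$ has not been determined for any fixed $d\ge2$ and $q\ge d+1$.

\medskip\noindent\textbf{Upper bounds.}
A \emph{weak $\eps$-net} for a finite set $P\subset\R^d$ is a set that meets every convex set containing at least $\eps|P|$ points of $P$. Let $f_d(\eps)$ be the least size that suffices for all $P$; it is finite by a theorem of Alon, B\'ar\'any, F\"uredi and Kleitman~\cite{ABFK92}. The Alon--Kleitman method finds a fractional piercing and then rounds it with a weak net. Keller, Smorodinsky and Tardos~\cite{KST18} sharpened the first step and obtained, for fixed $d$ and $q$,
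\[
  \HD_d(p,q)\le f_d\bigl(c\,p^{-\frac{q-1}{q-d}}\bigr)
\]
with a constant $c>0$. The best weak nets are due to Rubin~\cite{Rub22,Rub26}, whose exponent is $3/2$ in the plane and roughly $d-1/2$ in general. In particular, $\HD_2(p,3)\le p^{3+o(1)}$. For small parameters, Lee~\cite{Lee26} has just proved that $\HD_2(4,3)=4$.

\medskip\noindent\textbf{Lower bounds from hyperplanes and slabs.}
After a series of constructions based on lines and hyperplanes~\cite{KS21,RN26,KS26,CGS26}, Keller~\cite{Kel26} used random thin slabs and hypergraph containers to prove that
\begin{equation}\label{eq:keller}
  \HD_d(p,q)\ge p^{\frac{q-1}{q-d}-o(1)},
  \qquad\text{and in particular}\qquad
  \HD_2(p,3)=\Omega\Bigl(\frac{p^2\log\log p}{\log^7p}\Bigr).
\end{equation}
She observed that this exponent is optimal for families of bounded VC dimension, and asked about general convex sets. For the plane, she suggested proving tightness through a nearly linear bound on $f_2(\eps)$. No such bound is known.

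\medskip\noindent\textbf{Lower bounds from weak nets.}
Sets of measure at least $q/p$ in a probability space have the $(p,q)$ property, so $\HD_d(p,q)\ge f_d(q/p)$; see~\cite{KS21}. For many years the best lower bound on $f_d(\eps)$ was the bound $\Omega(\eps^{-1}\log^{d-1}(1/\eps))$ of Bukh, Matou\v sek and Nivasch~\cite{BMN11}. Bhore, Browne and Zheng~\cite{BBZ26} recently proved that for $d\ge3$,
\begin{equation}\label{eq:bbz}
  f_d(\eps)=\Omega_d(\eps^{-\gamma_d}),\qquad
  \gamma_d=\frac12\Bigl\lfloor\frac{\sqrt{8d+25}-1}{2}\Bigr\rfloor=\sqrt{d/2}+O(1).
\end{equation}
The exponent in \eqref{eq:keller} tends to $1$ as $q$ grows, so \eqref{eq:bbz} gives the better bound on $\HD_d(p,q)$ for large $q$.

\subsection{Our results}

Let $m_d$ be the largest integer $m$ with $m(m+3)/2-1\le d$, that is,
\[
  m_d=\Bigl\lfloor\frac{\sqrt{8d+17}-3}{2}\Bigr\rfloor=\sqrt{2d}-O(1).
\]

\begin{theorem}\label{thm:lower}
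For every $d\ge4$ there is $c_d>0$ such that
\[
  \HD_d(p,q)\ge c_d\,(p/q)^{m_d}
  \qquad\text{and}\qquad
  f_d(\eps)\ge c_d\,\eps^{-m_d}
\]
for all $p\ge q\ge d+1$ and all $0<\eps\le1$.
\end{theorem}

\begin{theorem}\label{thm:upper}
We have $\HD_2(p,3)=O(p^2\log^{14}p)$. Hence, by \eqref{eq:keller},
\[
  \HD_2(p,3)=p^{2+o(1)}.
\]
\end{theorem}

\noindent\textbf{Discussion.}
The exponent $m_d$ is larger than $\gamma_d$ for every $d\ge4$ except $d=7$, where both equal $2$, and $m_d/\gamma_d\to2$ as $d\to\infty$. It is larger than the exponent in \eqref{eq:keller} exactly when
\[
  q>d+\frac{d-1}{m_d-1}=d+\sqrt{d/2}+O(1).
\]
Thus for $d\ge4$, $d\ne7$, Theorem~\ref{thm:lower} improves both earlier bounds by a power of $p$, for all but $O(\sqrt d)$ fixed values of $q$. The following table shows the first dimensions in which $m_d$ takes a new value.
\[
\begin{array}{l|cccc}
  d & 4 & 8 & 13 & 19\\ \hline
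  \text{exponent $\gamma_d$ in \eqref{eq:bbz}} & 3/2 & 2 & 5/2 & 3\\
  \text{exponent $m_d$ in Theorem~\ref{thm:lower}} & 2 & 3 & 4 & 5\\
  \text{least $q$ for which \eqref{eq:keller} is improved} & 8 & 12 & 18 & 24
\end{array}
\]
Since $c_d$ does not depend on $q$, the theorem also shows that the equality $\HD_d(p,q)=p-q+1$ requires $q=\Omega_d(p^{1-1/m_d})$. This strengthens the necessary condition $q=\Omega_d(p^{1-1/\gamma_d})$ noted in~\cite{Kel26b}.

Theorem~\ref{thm:upper} answers Keller's question for $d=2$, $q=3$, with no restriction on the convex sets. Its proof uses neither weak nets nor the fractional Helly theorem. We have not tried to optimize the power of the logarithm.

\medskip\noindent\textbf{Open problem.}
Is $\HD_d(p,d+1)=p^{d+o(1)}$ for every $d$? We prove this only for $d=2$, and Theorem~\ref{thm:lower} does not improve \eqref{eq:keller} at $q=d+1$. The step of our upper bound that we could not extend to higher dimensions is Proposition~\ref{prop:triple}.

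\subsection{Organization of the paper}

Section~\ref{sec:overview} explains the ideas of both proofs and their relation to earlier work. Theorem~\ref{thm:lower} is proved in Section~\ref{sec:lower} and Theorem~\ref{thm:upper} in Section~\ref{sec:upper}. These two sections are independent of each other.

\section{Proof overview}\label{sec:overview}

\subsection{The lower bound on \texorpdfstring{$\HD_d(p,q)$}{HDd(p,q)}}

\textbf{Lifting slabs.}
Bhore, Browne and Zheng~\cite{BBZ26} apply a quadratic map to an integer grid with many point--hyperplane incidences. Their key observation is that a convex combination of lifted points either reveals the hyperplane containing the points, or uses only points of a smaller flat, which can then be deleted. We use this idea, and in $\R^4$ we use exactly their map. However, we replace the exact incidences by slabs of width $2w$ in $\R^m$, as Keller~\cite{Kel26} did for hyperplane constructions. This removes the loss imposed by incidence bounds of Szemer\'edi--Trotter type: there are about $w^{-m}$ essentially different slabs, each of measure about $w$.

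\medskip\noindent\textbf{Two ellipsoids.}
For slabs we need a quantitative form of the dichotomy above. A point $z$ of the lifted space records a second-moment matrix $M$. The slabs whose lifted hulls contain $z$ have their coefficients in an ellipsoid of volume $O(w^m/\sqrt{\det M})$. To remove $z$ from such a hull, it suffices to delete the part of the slab above a second ellipsoid, of volume $O(\sqrt{\det M})$. The determinant cancels in the product. So a single point costs a random slab an expected $O(w^m)$ fraction of its measure, and $\Omega(w^{-m})$ points are needed to use up half of it. A similar balance between the chance of capturing a net point and the cost of avoiding it underlies Matou\v sek's lower bound for fixed $\eps$ and growing dimension~\cite{Mat02}.

\subsection{The upper bound on \texorpdfstring{$\HD_2(p,3)$}{HD2(p,3)}}

\textbf{Short lists in place of crossing points.}
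For lines, a quadratic bound is easy. A maximal subfamily with no three concurrent lines has fewer than $p$ members, and every other line passes through one of its crossings. For convex sets $K,K'$ we replace the crossing by a list $Z(K,K')$ of polylogarithmically many points. We also divide the family into \emph{types}, so that the following statements hold for all triples outside an exceptional set.
\begin{enumerate}
\item[(A)] If three members have a common point, then one of them contains a point from the list of the other two.
\item[(B)] The lists depend only on the types, and there are $2^{O(\log^4p)}$ types.
\end{enumerate}
The lists are obtained by dyadic rounding. The coarsest dyadic point of an interval is among logarithmically many candidates that can be computed from \emph{any} point of the interval. So three pairs of sets, each of which knows one abscissa, can agree on a vertical line. In the same way, two sets can agree on a point of that line. Dyadic families of vertical lines already appear in the planar weak nets of~\cite{ABFK92}.

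\medskip\noindent\textbf{Piercing whole types.}
Sample $4p$ members from a distribution $\nu$ on the family, and suppose that no triple is exceptional. By (A) and (B), for at least half of the sampled members, the lists of the other sampled pairs pierce \emph{every} member of the same type. Otherwise we could replace many sampled members by unpierced ones and violate the $(p,3)$ property. By symmetry, as in Clarkson's sampling argument~\cite{Cla95}, the lists of a random sample then pierce the whole type of a $\nu$-random member with constant probability. The number of repetitions we need is only the logarithm of the number of types.

\medskip\noindent\textbf{A fixed point.}
The dyadic points are quantiles that depend on $\nu$, and exceptional triples are rare only with respect to $\nu$. On the other hand, $\nu$ should be the distribution of a member missed by our random point set. Brouwer's theorem lets us meet both requirements at once. Topological methods have been used for piercing in other ways by Tardos~\cite{Tar95}, Kaiser~\cite{Kai97} and Lee~\cite{Lee26}, among others.

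\section{The lower bound on \texorpdfstring{$\HD_d(p,q)$}{HDd(p,q)}}\label{sec:lower}

In this section we prove Theorem~\ref{thm:lower}. Put $m=m_d\ge2$.

\subsection{The lifted slabs}

Let $Q=[0,1]^{m-1}$ and $B=Q\times[-1,m+1]$. For $x\in\R^{m-1}$, write $\hat x=(1,x)\in\R^m$, viewed as a column vector. Let $\mathbb A$ be the affine space of pairs $(M,v)$ in which $v\in\R^m$ and $M$ is a symmetric $m\times m$ matrix with upper left entry $1$. Its dimension is $m(m+3)/2-1\le d$, so we may regard it as an affine subspace of $\R^d$. Define the injective map
\[
  \psi:B\to\mathbb A,\qquad \psi(x,y)=(\hat x\hat x^{\tp},\,y\hat x),
\]
and let $\mu$ be the image under $\psi$ of the uniform probability measure on $B$.

Fix $0<w\le1$. For $a\in[0,1]^m$ and a compact set $A\subseteq Q$, put
\[
  S(a,A)=\{(x,y):x\in A,\ |y-a\cdot\hat x|\le w\}\subseteq B,
  \qquad K(a,A)=\conv\psi(S(a,A)).
\]
Let $\mathcal K_w$ be the infinite family of all sets $K(a,A)$ with $\vol(A)\ge1/2$. Its members are compact and convex, and
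\begin{equation}\label{eq:heavy}
  \mu(K)\ge\frac{w}{m+2}\qquad\text{for every }K\in\mathcal K_w.
\end{equation}

\subsection{The cost of avoiding a point}

\begin{lemma}\label{lem:ellipsoids}
There is a constant $C_m$ with the following property. For every $z\in\mathbb A$ there are closed sets $P_z\subseteq[0,1]^m$ and $D_z\subseteq Q$ such that
\[
  \vol_m(P_z)\,\vol_{m-1}(D_z)\le C_mw^m,
\]
and such that $z\in K(a,A)$ implies both $a\in P_z$ and $A\cap D_z\ne\emptyset$.
\end{lemma}

\begin{proof}
Write $z=(M,v)$. If $z\in K(a,A)$, there is a random point $(x,y)$, taking finitely many values in $S(a,A)$, for which
\[
  M=\Ex[\hat x\hat x^{\tp}],\qquad v=\Ex[y\hat x].
\]
If $M$ is not positive semidefinite, this never happens, and we take both sets to be empty.

If $M$ is positive semidefinite and singular, fix a nonzero vector $u$ in its kernel. Every representation as above has $\Ex(u\cdot\hat x)^2=0$. So we may take $P_z=[0,1]^m$ and $D_z=\{x\in Q:u\cdot\hat x=0\}$, which has volume zero.

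Now suppose that $M$ is positive definite, and set
\begin{align*}
  P_z&=\{a\in[0,1]^m:(M^{-1}v-a)^{\tp}M(M^{-1}v-a)\le w^2\},\\
  D_z&=\{x\in Q:\hat x^{\tp}M^{-1}\hat x\le m\}.
\end{align*}
Let $z\in K(a,A)$. Since $\Ex[\hat x^{\tp}M^{-1}\hat x]=\operatorname{tr}(M^{-1}M)=m$, some value of $x$ lies in $A\cap D_z$. Next, the vector $u=M^{-1}v-a$ satisfies $Mu=\Ex[(y-a\cdot\hat x)\hat x]$. By the Cauchy--Schwarz inequality,
\[
  u^{\tp}Mu=\Ex[(y-a\cdot\hat x)(u\cdot\hat x)]\le w\sqrt{u^{\tp}Mu},
\]
and hence $a\in P_z$.

It remains to bound the volumes. Let $\kappa_k$ be the volume of the unit ball in $\R^k$. The set $P_z$ lies in an ellipsoid of volume $\kappa_mw^m/\sqrt{\det M}$. For $D_z$, write
\[
  M=\begin{pmatrix}1&c^{\tp}\\ c&cc^{\tp}+\Sigma\end{pmatrix}.
\]
Then $\Sigma$ is positive definite, $\det\Sigma=\det M$, and
$\hat x^{\tp}M^{-1}\hat x=1+(x-c)^{\tp}\Sigma^{-1}(x-c)$.
Thus $D_z$ lies in an ellipsoid of volume $\kappa_{m-1}(m-1)^{(m-1)/2}\sqrt{\det M}$. The lemma follows with $C_m=\kappa_m\kappa_{m-1}(m-1)^{(m-1)/2}$.
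\end{proof}

\subsection{The piercing bound}

\begin{proposition}\label{prop:piercing}
Some finite subfamily of $\mathcal K_w$ has piercing number at least $(2C_mw^m)^{-1}$.
\end{proposition}

\begin{proof}
Let $k$ be the largest integer smaller than $(2C_mw^m)^{-1}$, and let $Y\subset\mathbb A$ have at most $k$ points. Choose $a$ uniformly from $[0,1]^m$, and let $U_a$ be the union of the sets $D_z$ over those $z\in Y$ for which $a\in P_z$. By Lemma~\ref{lem:ellipsoids},
\[
  \Ex\vol(U_a)\le\sum_{z\in Y}\vol(P_z)\vol(D_z)<\frac12.
\]
Fix $a$ with $\vol(U_a)<1/2$, and take a compact set $A\subseteq Q\setminus U_a$ of volume at least $1/2$. By the same lemma, $K(a,A)$ contains no point of $Y$.

All members of $\mathcal K_w$ lie in the compact set $\conv\psi(B)$. For each member, the $k$-tuples of points that miss it form an open subset of $(\conv\psi(B))^k$. We have shown that these open sets cover that space. A finite subcover gives a finite subfamily that no $k$ points pierce.
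\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
By decreasing $c_d$, we may assume that $p/q$ and $1/\eps$ are at least $2(m+2)$.

For the first bound, apply Proposition~\ref{prop:piercing} with $w=(m+2)q/p$. If necessary, add members of $\mathcal K_w$ until the subfamily has at least $p$ members. By \eqref{eq:heavy}, the measures of any $p$ members sum to at least $q$, so some point lies in $q$ of them. Thus the subfamily has the $(p,q)$ property, and its piercing number is $\Omega_m((p/q)^m)$.

For the second bound, take $w=2(m+2)\eps$. Each member of the finite subfamily has measure at least $2\eps$. By the law of large numbers, there is a finite set $P$, sampled from $\mu$, such that every member contains at least $\eps|P|$ points of $P$. Every weak $\eps$-net for $P$ pierces the subfamily, and so has size $\Omega_m(\eps^{-m})$.
\end{proof}

\section{The upper bound on \texorpdfstring{$\HD_2(p,3)$}{HD2(p,3)}}\label{sec:upper}

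In this section we prove Theorem~\ref{thm:upper}. Section~\ref{sec:grids} sets up the dyadic rounding. Section~\ref{sec:lists} defines the lists and proves (A), Section~\ref{sec:types} proves (B), and Section~\ref{sec:fixed} gives the fixed point argument. All implicit constants are absolute. We assume that $p$ is large and put
\[
  h=\lceil8\log_2p\rceil.
\]

Let $\F$ be a finite family of nonempty convex sets in the plane with the $(p,3)$ property. We regard $\F$ as indexed, so different members may coincide as sets. Choose a point in the intersection of each intersecting subfamily, and replace each member by the convex hull of the chosen points that it contains. Then take the Minkowski sum of each member with a sufficiently small square centered at the origin. Neither step changes which subfamilies intersect, so neither changes $\tau(\F)$. We may therefore assume that the members are convex polygons, and that every intersecting subfamily has a common interior point.

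By a \emph{line} we mean a nonvertical line, which we identify with an affine function. For $K\in\F$, let $[l_K,r_K]$ be its projection to the $x$-axis, and let $K^x=\{y:(x,y)\in K\}$. Fix a line $s_K$ through a leftmost and a rightmost vertex of $K$, and call it the \emph{spine} of $K$. Then $s_K(x)\in K^x$ for all $x\in[l_K,r_K]$. Let $X$ be the finite set consisting of the abscissas of all vertices of members and of all crossings of distinct spines.

\subsection{Rulers and grids}\label{sec:grids}

Let $\sigma$ be a finitely supported probability measure on $\R$. For $0<u<1$, a \emph{$u$-quantile} is a point $t$ of the support with
\[
  \sigma((-\infty,t))\le u\le\sigma((-\infty,t]).
\]
There are one or two such points. A \emph{ruler of depth $k$} for $\sigma$ is a choice of a $u$-quantile $\rho(u)$ for each $u=i/2^k$ with $0<i<2^k$. The function $\rho$ is necessarily nondecreasing. Put
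\[
  R_j=\{\rho(i/2^j):0<i<2^j\},\qquad\text{so that}\qquad
  \emptyset=R_0\subseteq R_1\subseteq\dots\subseteq R_k.
\]
The points of $R_k$ are the \emph{marks}, and the components of $\R\setminus R_k$ are the \emph{gaps}. A \emph{cell} is a mark or a gap. For $x\in\R$ and $1\le j\le k$, let
\[
  x_j^-=\max\{t\in R_j:t\le x\},\qquad x_j^+=\min\{t\in R_j:t\ge x\},
\]
when these exist. Let $N(x)$ be the set of all these numbers. It has at most $2k$ elements and depends only on the cell of $x$.

\begin{lemma}\label{lem:ruler}
Rulers have the following properties.
\begin{enumerate}
\item[(a)] Every gap has measure at most $2^{-k}$.
\item[(b)] An interval that misses $R_{j-1}$ contains at most one point of $R_j$.
\item[(c)] If an interval $J$ contains a mark, then some mark in $J$ belongs to $N(x)$ for every $x\in J$.
\item[(d)] For fixed $\sigma$, $x$ and $j$, each of $x_j^-$ and $x_j^+$ takes at most four values as the ruler varies.
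\end{enumerate}
\end{lemma}

\begin{proof}
A bounded gap has the form $(\rho(u),\rho(u+2^{-k}))$, so its measure is at most $2^{-k}$ by the definition of a quantile. The two unbounded gaps are treated in the same way. This proves (a).

Two distinct points of $R_j\setminus R_{j-1}$ have the form $\rho(i/2^j)$ and $\rho(i'/2^j)$ with $i$ and $i'$ odd. An even integer between $i$ and $i'$ gives a point of $R_{j-1}$ between them, which proves (b).

For (c), take the least $j$ for which $R_j$ meets $J$. By (b), the intersection is a single point. For every $x\in J$, this point is $x_j^-$ or $x_j^+$.

For (d), put $F=\sigma((-\infty,x])$. If $\rho(u)\le x$ then $u\le F$, and if $\rho(u)>x$ then $u\ge F$. Hence the largest $i$ with $\rho(i/2^j)\le x$ satisfies $2^jF-1\le i\le2^jF$. There are at most two such integers, and at most two quantiles for each. The argument for $x_j^+$ is symmetric.
\end{proof}

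\paragraph{Grids.}
A \emph{state} is a pair $\omega=(\nu,\lambda)$, where $\nu$ is a probability measure on $\F$ and $\lambda$ is a probability measure on $X$. The set $\Omega$ of states is a product of two simplices. Let $\bar\nu$ and $\bar\lambda$ be the averages of $\nu$ and $\lambda$ with the uniform measures on $\F$ and $X$. They have full support, and $\nu\le2\bar\nu$ and $\lambda\le2\bar\lambda$. A \emph{grid} for $\omega$ consists of
\begin{itemize}
\item a \emph{horizontal ruler} of depth $h$ for $\bar\lambda$, and
\item for each $\xi\in X$, a \emph{vertical ruler} of depth $2h$ for the distribution of $s_K(\xi)$, where $K$ is drawn from $\bar\nu$.
\end{itemize}
Let $\G(\omega)$ be the nonempty set of grids for $\omega$. The supports of these measures do not depend on $\omega$, so only finitely many grids occur in total. For each of them, the condition of belonging to $\G(\omega)$ is a system of weak inequalities between continuous functions of $\omega$. Hence every $\omega\in\Omega$ has an open neighborhood $O_\omega$ such that
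\begin{equation}\label{eq:usc}
  \G(\omega')\subseteq\G(\omega)\qquad\text{for all }\omega'\in O_\omega.
\end{equation}

The definitions that follow refer to a fixed grid. The symbols $R_j$, $x_j^\pm$ and $N(x)$ refer to its horizontal ruler, and $N_\xi(y)$ refers to its vertical ruler at $\xi$. Marks, gaps and cells are horizontal unless we call them vertical.

\paragraph{Windows.}
A \emph{window} is a closed interval bounded by two consecutive points of some $R_j$. Since the sets $R_j$ are nested, of two windows with a common interior point, one contains the other.

We assign a set $W(K)$ of windows to each $K\in\F$. Write $l=l_K$ and $r=r_K$. If $[l,r]$ contains no mark, put $W(K)=\emptyset$. Otherwise let $j_0$ be the least index for which $R_{j_0}$ meets $[l,r]$, and let $W(K)$ consist of the intervals of positive length among
\begin{equation}\label{eq:windows}
  [l_{j+1}^+,l_j^+],\qquad[r_j^-,r_{j+1}^-],\qquad j_0\le j<h.
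\end{equation}
By Lemma~\ref{lem:ruler}(b), these are windows and $l_{j_0}^+=r_{j_0}^-$. They lie in $[l,r]$, and they cover every point strictly between the first and the last mark in $[l,r]$.

\paragraph{Rounding a line.}
For a window $I=[a,b]$ and a line $\ell$, let $\Gamma(I,\ell)$ be the set of lines $\ell'$ with
\[
  \ell'(a)\in N_a(\ell(a))\qquad\text{and}\qquad\ell'(b)\in N_b(\ell(b)).
\]
There are at most $16h^2$ such lines. Two lines are \emph{close} if, for some mark $\xi$, their values at $\xi$ lie in the same gap of the vertical ruler at $\xi$. Below, ``between'' always includes the endpoints.

\begin{lemma}\label{lem:between}
Let $\ell_1$ and $\ell_2$ be lines that are not close.
\begin{enumerate}
\item[(a)] For every mark $\xi$, some element of $N_\xi(\ell_1(\xi))\cap N_\xi(\ell_2(\xi))$ lies between $\ell_1(\xi)$ and $\ell_2(\xi)$.
\item[(b)] If the lines do not meet over a window $I$, then some line in $\Gamma(I,\ell_1)\cap\Gamma(I,\ell_2)$ lies between them throughout $I$.
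\end{enumerate}
\end{lemma}

\begin{proof}
The closed interval between $\ell_1(\xi)$ and $\ell_2(\xi)$ contains a vertical mark, so (a) follows from Lemma~\ref{lem:ruler}(c). For (b), apply (a) at both endpoints of $I$ and join the two resulting points.
\end{proof}

\subsection{The lists}\label{sec:lists}

A \emph{guide} of $K$ is a pair $(I,\ell)$ with $I\in W(K)$ and $\ell\in\Gamma(I,s_K)$. Each member has at most $32h^3$ guides. The \emph{contact} of a guide is the least $e\in X\cap I$ with $\ell(e)\in K^e$, if there is one.

\begin{lemma}\label{lem:contact}
Let $(I,\ell)$ be a guide of $K$ such that $\ell\ge s_K$ on $I$ or $\ell\le s_K$ on $I$. If $\ell(x)\in K^x$ for some $x\in I$, then the guide has a contact $e$, and $\ell(\xi)\in K^\xi$ for every $\xi$ between $e$ and $x$.
\end{lemma}

\begin{proof}
By symmetry, assume that $\ell\ge s_K$ on $I$. The function $(t,y)\mapsto y-\ell(t)$ has a nonnegative maximum on the polygon $K\cap(I\times\R)$, attained at a vertex $(t,y)$. Then $t\in X\cap I$ and $s_K(t)\le\ell(t)\le y$, so $\ell(t)\in K^t$. Thus the contact exists. The last assertion follows from convexity.
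\end{proof}

For $K,K'\in\F$, the set $E(K,K')\subseteq X$ of \emph{anchors} consists of
\begin{itemize}
\item the numbers $l_K,r_K,l_{K'},r_{K'}$;
\item the endpoints of the windows in $W(K)\cup W(K')$;
\item the contacts of the guides of $K$ and of $K'$;
\item the abscissa of the crossing of $s_K$ and $s_{K'}$, if these lines are distinct and meet over some window.
\end{itemize}
For a mark $\xi$, let $V_\xi(K)$ consist of the elements of $N_\xi(s_K(\xi))$, together with all numbers $\ell(\xi)$ and $\ell'(\xi)$ for which
\[
  \ell\in\Gamma(I,s_K),\qquad\ell'\in\Gamma(I',\ell),\qquad
  \text{$I$ and $I'$ are windows containing $\xi$.}
\]
Here $I$ and $I'$ need not belong to $W(K)$. The \emph{list} of the pair $K,K'$ is
\[
  Z(K,K')=\bigl\{(\xi,y):\ \xi\in N(e)\text{ for some }e\in E(K,K'),\ \ y\in V_\xi(K)\cup V_\xi(K')\bigr\}.
\]

Call the pair $K,K'$ \emph{regular} if $s_{K'}$ is close neither to $s_K$ nor to the line of any guide of $K$, and the same holds with $K$ and $K'$ exchanged. Call a triple $K_1,K_2,K_3$ \emph{regular} if its three pairs are regular and no gap meets all three sets $E(K_1,K_2)$, $E(K_1,K_3)$ and $E(K_2,K_3)$. Repeated members are allowed in these definitions. The precise form of (A) is the following.

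\begin{proposition}\label{prop:triple}
If a regular triple $K_1,K_2,K_3$ has a common point, then $K_i$ meets $Z(K_j,K_k)$ for some ordering $(i,j,k)$ of $\{1,2,3\}$.
\end{proposition}

We deduce it from a statement about pairs.

\begin{lemma}\label{lem:pair}
Let $K,K'$ be a regular pair, and suppose that $K^x\cap K'^x\ne\emptyset$ for some $x\notin X$. Then there is $e\in E(K,K')$ such that, for every mark $\xi$ between $e$ and $x$,
\begin{equation}\label{eq:pair}
  K^\xi\cap V_\xi(K')\ne\emptyset\qquad\text{or}\qquad K'^\xi\cap V_\xi(K)\ne\emptyset.
\end{equation}
\end{lemma}

\begin{proof}
If $x$ lies in no window of $W(K)$, then one of the intervals $[l_K,x]$ and $[x,r_K]$ contains no mark. We take $e=l_K$ or $e=r_K$ accordingly, and there is nothing to check. The same applies to $K'$. So let $x\in I\in W(K)$ and $x\in I'\in W(K')$. Since $x\notin X$, it is interior to both windows, and by symmetry we may assume that $I\subseteq I'$. In each case below we choose $e\in I$, so that every relevant mark $\xi$ lies in both windows.

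\smallskip
\emph{Case 1: the spines meet over $I$.}
Let $e$ be the abscissa of their crossing, or an endpoint of $I$ if they coincide. The point $(e,s_K(e))$ lies in $K\cap K'$. By convexity, $K^\xi$ and $K'^\xi$ intersect for every mark $\xi$ between $e$ and $x$. Their union is then an interval containing $s_K(\xi)$ and $s_{K'}(\xi)$. By Lemma~\ref{lem:between}(a), it contains an element of $V_\xi(K)\cap V_\xi(K')$, which gives \eqref{eq:pair}.

\smallskip
In the remaining cases the spines do not meet over $I$. Lemma~\ref{lem:between}(b) gives a line $\ell\in\Gamma(I,s_K)\cap\Gamma(I,s_{K'})$ that lies between them throughout $I$. Thus $(I,\ell)$ is a guide of $K$, and
\begin{equation}\label{eq:shared}
  \ell(\xi)\in V_\xi(K)\cap V_\xi(K')\qquad\text{for every mark }\xi\in I.
\end{equation}
The interval $K^x\cup K'^x$ contains $s_K(x)$ and $s_{K'}(x)$, so it contains $\ell(x)$.

\smallskip
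\emph{Case 2: $\ell(x)\in K^x$.}
Let $e$ be the contact of $(I,\ell)$. Lemma~\ref{lem:contact} and \eqref{eq:shared} give \eqref{eq:pair}.

\smallskip
\emph{Case 3: $\ell(x)\in K'^x$, and $\ell$ meets $s_{K'}$ over $I'$.}
The affine function $\ell-s_{K'}$ does not change sign on $I$. If it vanishes in the interior of $I$, it therefore vanishes identically. So in any event it has a zero $c\in I'$ outside the interior of $I$. The set $K'$ contains the part of $\ell$ between the abscissas $c$ and $x$. Let $e$ be the endpoint of $I$ that lies between $c$ and $x$. Then \eqref{eq:shared} gives \eqref{eq:pair}.

\smallskip
\emph{Case 4: $\ell(x)\in K'^x$, and $\ell$ does not meet $s_{K'}$ over $I'$.}
Since the pair is regular, $\ell$ and $s_{K'}$ are not close. Lemma~\ref{lem:between}(b) gives a line $\ell'\in\Gamma(I',\ell)\cap\Gamma(I',s_{K'})$ that lies between them throughout $I'$. In particular, $(I',\ell')$ is a guide of $K'$ and $\ell'(x)\in K'^x$. By Lemma~\ref{lem:contact}, this guide has a contact $c$. Let $e$ be the point of $I$ nearest to $c$. It is either $c$ or an endpoint of $I$, so it is an anchor. Every mark $\xi$ between $e$ and $x$ also lies between $c$ and $x$, and hence satisfies $\ell'(\xi)\in K'^\xi\cap V_\xi(K)$.
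\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:triple}]
The three members have a common interior point, and so they have a common point with abscissa $x\notin X$. Let $e_{12},e_{13},e_{23}$ be the anchors that Lemma~\ref{lem:pair} gives for the three pairs, with the subscripts read as unordered. Let $J$ be the smallest closed interval containing them. They do not lie in one gap, so $J$ contains a mark. By Lemma~\ref{lem:ruler}(c), there is a mark
\[
  \xi\in J\cap N(e_{12})\cap N(e_{13})\cap N(e_{23}).
\]
The three intervals that join $x$ to the anchors cover $J$, so $\xi$ lies between $x$ and some $e_{ij}$. By \eqref{eq:pair}, after exchanging $i$ and $j$ if necessary, $K_i$ contains a point $(\xi,y)$ with $y\in V_\xi(K_j)$. Let $k$ be the third index. Since $\xi\in N(e_{jk})$, this point belongs to $Z(K_j,K_k)$.
\end{proof}

\subsection{Counting types and list points}\label{sec:types}

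The \emph{type} of a member $K$ consists of the following data:
\begin{enumerate}
\item[(T1)] the cells containing $l_K$ and $r_K$;
\item[(T2)] for each mark $\xi$, the vertical cell at $\xi$ containing $s_K(\xi)$;
\item[(T3)] for each guide of $K$, whether it has a contact, and if so, the cell containing it.
\end{enumerate}
Note that (T1) determines $W(K)$, and that (T1) and (T2) together determine the guides.

\begin{lemma}\label{lem:types}
There are $2^{O(h^4)}$ types. Whether a pair or a triple is regular depends only on the types of its members. The list of a regular pair also depends only on the two types.
\end{lemma}

\begin{proof}
There are fewer than $2^{h+1}$ cells, so there are $2^{O(h)}$ choices for (T1). The data in (T2) are determined by whether $s_K$ passes above, through or below each of fewer than $2^{3h}$ points. In the plane of coefficients of $s_K$, these points correspond to fewer than $2^{3h}$ straight lines, whose arrangement has $O(2^{6h})$ faces of all dimensions. Given (T1) and (T2), there are at most $(2^{h+1})^{32h^3}$ choices for (T3). This proves the first assertion.

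The regularity of a pair, and the sets $V_\xi(K)$, are determined by (T1) and (T2). We claim that for a regular pair $K,K'$, the two types determine which cells meet $E(K,K')$. This is immediate for all anchors other than the crossing of the spines. If there is only one mark, there are no windows and no such anchor. Suppose there are at least two marks. At each mark $\xi$, the numbers $s_K(\xi)$ and $s_{K'}(\xi)$ either lie in different vertical cells or equal the same vertical mark. So (T2) determines the sign of $s_K-s_{K'}$ at every mark. These signs determine whether this affine function vanishes identically. If it does not, they determine whether it has a zero between the first and the last mark, and the cell of that zero. This proves the claim.

Since $N(e)$ depends only on the cell of $e$, the claim implies the remaining assertions.
\end{proof}

A state can have many grids, because quantiles need not be unique. For the fixed point argument we need the lists to remain short when all these grids are used together. Indicate the grid by a superscript, and put
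\[
  E_\omega(K,K')=\bigcup_{G\in\G(\omega)}E^G(K,K'),\qquad
  Z_\omega(K,K')=\bigcup_{G\in\G(\omega)}Z^G(K,K').
\]

\begin{lemma}\label{lem:size}
There is an absolute constant $C$ such that $|E_\omega(K,K')|\le Ch^3$ and $|Z_\omega(K,K')|\le Ch^{10}$ for all $\omega\in\Omega$ and $K,K'\in\F$.
\end{lemma}

\begin{proof}
In each count below, we include the objects arising from all grids in $\G(\omega)$. By Lemma~\ref{lem:ruler}(d), the sets $N(x)$ for a fixed $x$ contain $O(h)$ numbers in total. The same holds for $N_\xi(y)$ with $\xi$ and $y$ fixed. Hence, for fixed $I$ and $\ell$, the sets $\Gamma(I,\ell)$ contain $O(h^2)$ lines in total.

Applying Lemma~\ref{lem:ruler}(d) to the endpoints in \eqref{eq:windows}, we see that $O(h)$ windows can occur in $W(K)$. So $O(h^3)$ guides of $K$ can occur. The contact of a given guide does not depend on the grid, and the first bound follows. Consequently $O(h^4)$ abscissas occur in $Z_\omega(K,K')$.

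Fix one such abscissa $\xi$, and let $\delta>0$ be smaller than every distance between distinct points of $X$. Every window containing $\xi$ has the form $[x_j^-,x_j^+]$, where $x=\xi-\delta$ or $x=\xi+\delta$. By Lemma~\ref{lem:ruler}(d), there are $O(h)$ such windows. Choosing $I,\ell,I',\ell'$ in this order shows that the sets $V_\xi(K)$ contain $O(h\cdot h^2\cdot h\cdot h^2)=O(h^6)$ numbers in total. This gives the second bound.
\end{proof}

\subsection{The fixed point and the piercing bound}\label{sec:fixed}

Put $n=4p$. Let $\Theta=2^{O(h^4)}$ be the bound on the number of types from Lemma~\ref{lem:types}, and choose an integer $L=O(h^4)$ with
\begin{equation}\label{eq:L}
  \Theta\,(7/8)^L<1/8.
\end{equation}
We prove that $\tau(\F)\le CLn^2h^{10}$, which gives Theorem~\ref{thm:upper}. Suppose that this fails. For every set $Y$ of at most $CLn^2h^{10}$ points in the plane, fix a member $K_Y\in\F$ disjoint from $Y$.

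\paragraph{A continuous map on the states.}
Choose finitely many states $\omega_1,\dots,\omega_b$ whose neighborhoods $O_{\omega_a}$ cover $\Omega$, and a continuous partition of unity $\varphi_1,\dots,\varphi_b$ subordinate to this cover. By \eqref{eq:usc}, if $\varphi_a(\omega)>0$ and $G\in\G(\omega)$, then
\begin{equation}\label{eq:contain}
  E^G(K,K')\subseteq E_{\omega_a}(K,K')\quad\text{and}\quad
  Z^G(K,K')\subseteq Z_{\omega_a}(K,K')\qquad\text{for all }K,K'\in\F.
\end{equation}

Given $\omega=(\nu,\lambda)$, choose a random index $a$ with probabilities $\varphi_a(\omega)$. Independently of $a$ and of each other, draw members $K$, $K'$ and $K_{t,i}$ from $\nu$, for $1\le t\le L$ and $1\le i\le n-1$. Let $\lambda'$ be the distribution of a uniformly random element of the nonempty set $E_{\omega_a}(K,K')$. Let $\nu'$ be the distribution of $K_Y$, where
\begin{equation}\label{eq:Y}
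  Y=\bigcup_{t=1}^L\ \bigcup_{1\le i<j\le n-1}Z_{\omega_a}(K_{t,i},K_{t,j}).
\end{equation}
By Lemma~\ref{lem:size}, $Y$ is small enough for $K_Y$ to be defined.

Every coordinate of $(\nu',\lambda')$ is a polynomial in the coordinates of $\nu$ and the numbers $\varphi_a(\omega)$. Hence $\omega\mapsto(\nu',\lambda')$ is a continuous map from $\Omega$ to itself, and by Brouwer's theorem it has a fixed point. From now on, $\omega=(\nu,\lambda)$ is a fixed point. We also fix one grid $G\in\G(\omega)$. Anchors, lists, types and regularity refer to this grid.

\paragraph{Random triples are regular.}
Here we use the equation $\lambda'=\lambda$.

\begin{lemma}\label{lem:regular}
Let $K_1,\dots,K_n$ be independent samples from $\nu$. With probability at least $1/2$, the triple $K_i,K_j,K_k$ is regular for all $i<j<k$.
\end{lemma}

\begin{proof}
Let $K$ and $K'$ be independent samples, and condition on $K$. Its spine and guides give $O(h^3)$ lines, and there are fewer than $2^h$ marks. By Lemma~\ref{lem:ruler}(a) and $\nu\le2\bar\nu$, the number $s_{K'}(\xi)$ lies in a specified vertical gap with probability at most $2\cdot2^{-2h}$. By a union bound and symmetry, the pair fails to be regular with probability $O(h^32^{-h})$.

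Now fix a gap $g$. Let $\chi(K,K')$ be the indicator of the event that $E(K,K')$ meets $g$, and put $\alpha=\Ex\chi(K,K')$. On this event, \eqref{eq:contain} and Lemma~\ref{lem:size} show that a uniformly random element of $E_{\omega_a}(K,K')$ lies in $g$ with probability at least $1/(Ch^3)$. Therefore
\[
  \alpha\le Ch^3\lambda'(g)=Ch^3\lambda(g)\le2Ch^32^{-h}.
\]
Put $\beta(K)=\Ex_{K'}\chi(K,K')$. Applying the Cauchy--Schwarz inequality first in $K_3$, and then in the pair $(K_1,K_2)$, gives
\[
  \Ex\bigl[\chi(K_1,K_2)\chi(K_1,K_3)\chi(K_2,K_3)\bigr]
  \le\Ex\Bigl[\chi(K_1,K_2)\sqrt{\beta(K_1)\beta(K_2)}\Bigr]
  \le\alpha^{3/2}.
\]
There are at most $2^h$ gaps. So a given triple fails to be regular with probability $O(h^{9/2}2^{-h/2})=O(p^{-4}\log^{9/2}p)$. A union bound over the $O(p^3)$ triples proves the lemma for large $p$.
\end{proof}

\paragraph{Piercing whole types.}
Say that a set of points \emph{eliminates} a type if it meets every member of $\F$ of that type. The next lemma is the only place where we use the $(p,3)$ property.

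\begin{lemma}\label{lem:eliminate}
Let $K_1,\dots,K_n\in\F$, and suppose that $K_i,K_j,K_k$ is regular for all $i<j<k$. Put
\[
  Y_i=\bigcup_{\substack{j<k\\ j,k\ne i}}Z(K_j,K_k).
\]
Then $Y_i$ eliminates the type of $K_i$ for at least $n/2$ indices $i$.
\end{lemma}

\begin{proof}
Otherwise, for at least $2p$ indices $i$, there is a member $K_i'$ that has the same type as $K_i$ and is disjoint from $Y_i$. Either some member occurs three times among the $K_i'$, or at least $p$ different members occur. In both cases there are three distinct indices whose members $K_i',K_j',K_k'$ have a common point. This triple is regular by Lemma~\ref{lem:types}. By Proposition~\ref{prop:triple}, after reordering the indices, $K_i'$ meets $Z(K_j',K_k')$. But Lemma~\ref{lem:types} gives $Z(K_j',K_k')=Z(K_j,K_k)\subseteq Y_i$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Draw $K_1,\dots,K_n$ independently from $\nu$, and define $Y_i$ as in Lemma~\ref{lem:eliminate}. For a type $T$, let $\nu(T)$ be the total mass of its members, and let $\pi(T)$ be the probability that $Y_n$ eliminates $T$.

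By Lemmas~\ref{lem:regular} and~\ref{lem:eliminate}, the expected number of indices $i$ for which $Y_i$ eliminates the type of $K_i$ is at least $n/4$. By symmetry, this event has probability at least $1/4$ for $i=n$. Since $Y_n$ is independent of $K_n$,
\begin{equation}\label{eq:quarter}
  \sum_T\nu(T)\pi(T)\ge\frac14.
\end{equation}

On the other hand, \eqref{eq:contain} shows that the random set $Y$ in \eqref{eq:Y} contains the union of $L$ independent copies of $Y_n$. If any of these copies eliminates $T$, then $K_Y$ does not have type $T$. The equation $\nu'=\nu$ says that $K_Y$ has distribution $\nu$, so
\[
  \nu(T)\le(1-\pi(T))^L\qquad\text{for every type }T.
\]
The types with $\pi(T)\le1/8$ contribute at most $1/8$ to the sum in \eqref{eq:quarter}. The other types contribute at most $\Theta(7/8)^L$, which is less than $1/8$ by \eqref{eq:L}. This contradicts \eqref{eq:quarter}. Hence
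\[
  \tau(\F)\le CLn^2h^{10}=O(p^2\log^{14}p).\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABFK92}
N.~Alon, I.~B\'ar\'any, Z.~F\"uredi and D.~J.~Kleitman,
Point selections and weak $\eps$-nets for convex hulls,
\emph{Combin. Probab. Comput.} \textbf{1} (1992), 189--200.

\bibitem{AK92}
N.~Alon and D.~J.~Kleitman,
Piercing convex sets and the Hadwiger--Debrunner $(p,q)$-problem,
\emph{Adv. Math.} \textbf{96} (1992), 103--112.

\bibitem{BBZ26}
S.~Bhore, R.~Browne and D.~W.~Zheng,
Strong lower bounds for weak epsilon-nets, arXiv:2610.40982, 2026.

\bibitem{BMN11}
B.~Bukh, J.~Matou\v sek and G.~Nivasch,
Lower bounds for weak epsilon-nets and stair-convexity,
\emph{Israel J. Math.} \textbf{182} (2011), 199--228.

\bibitem{CGS26}
W.~Chen, G.~Ge and Y.~Shu,
Hadwiger--Debrunner numbers from rainbow Tur\'an numbers and beyond, arXiv:2611.19281, 2026.

\bibitem{Cla95}
K.~L.~Clarkson,
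Las Vegas algorithms for linear and integer programming when the dimension is small,
\emph{J. ACM} \textbf{42} (1995), 488--499.

\bibitem{HD57}
H.~Hadwiger and H.~Debrunner,
\"Uber eine Variante zum Hellyschen Satz,
\emph{Arch. Math.} \textbf{8} (1957), 309--313.

\bibitem{Kai97}
T.~Kaiser,
Transversals of $d$-intervals,
\emph{Discrete Comput. Geom.} \textbf{18} (1997), 195--203.

\bibitem{Kel26}
C.~Keller,
Improved lower bound on the Hadwiger--Debrunner numbers, arXiv:2611.29166, 2026.

\bibitem{Kel26b}
C.~Keller,
On exact Hadwiger--Debrunner numbers, arXiv:2611.40068, 2026.

\bibitem{KS21}
C.~Keller and S.~Smorodinsky,
A new lower bound on Hadwiger--Debrunner numbers in the plane,
\emph{Israel J. Math.} \textbf{244} (2021), 649--680.

\bibitem{KS26}
C.~Keller and S.~Smorodinsky,
New quantitative bounds for the $(p,q)$-theorem for unions of convex sets, arXiv:2608.13176, 2026.

\bibitem{KST18}
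C.~Keller, S.~Smorodinsky and G.~Tardos,
Improved bounds on the Hadwiger--Debrunner numbers,
\emph{Israel J. Math.} \textbf{225} (2018), 925--945.

\bibitem{Lee26}
D.~Lee,
The planar Hadwiger--Debrunner $(4,3)$ number equals $4$, arXiv:2612.11695, 2026.

\bibitem{Mat02}
J.~Matou\v sek,
A lower bound for weak $\eps$-nets in high dimension,
\emph{Discrete Comput. Geom.} \textbf{28} (2002), 45--48.

\bibitem{RN26}
O.~Roche-Newton,
A general-position problem for planar line arrangements, arXiv:2607.25742, 2026.

\bibitem{Rub22}
N.~Rubin,
An improved bound for weak epsilon-nets in the plane,
\emph{J. ACM} \textbf{69} (2022), Article~32.

\bibitem{Rub26}
N.~Rubin,
Stronger bounds for weak epsilon-nets in higher dimensions,
\emph{Discrete Comput. Geom.} \textbf{76} (2026), 2612--2699.

\bibitem{Tar95}
G.~Tardos,
Transversals of $2$-intervals, a topological approach,
\emph{Combinatorica} \textbf{15} (1995), 123--134.

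\end{thebibliography}

\end{document}
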